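\documentclass[12pt]{amsart}

\usepackage{mathpazo}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\opnorm}[1]{\mathopen{|\mkern-1.5mu|\mkern-1.5mu|}#1\mathclose{|\mkern-1.5mu|\mkern-1.5mu|}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Amalgamations and $\ell_1$]{Amalgamations of classes of Banach spaces and the exceptional role of $\ell_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kurka proved that an analytic set of Banach spaces with a separable dual, or of separable reflexive spaces, embeds isometrically into one space of the same kind. We extend this to all analytic sets of separable spaces, with a universal space that has essentially no new subspaces apart from $\ell_1$ and one prescribed $\ell_p$. We also show that $\ell_1$ cannot be avoided: the class of separable spaces not containing $\ell_1$ is not strongly bounded, and Zippin's embedding theorem has no analogue for it.
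\end{abstract}
\maketitle

Following S.~A.~Argyros and P.~Dodos \cite{argyrosdodos}, one calls a class $\mathcal{P}$ of separable Banach spaces \emph{strongly bounded} when the members of any analytic subset of $\mathcal{P}$ embed isomorphically into a single member of $\mathcal{P}$. If the embeddings can always be taken isometric, we call $\mathcal{P}$ \emph{isometrically strongly bounded}.

Zippin's theorem \cite{zippin} places every space with a separable dual inside a space with a shrinking basis, and every separable reflexive space inside a reflexive space with a basis. P.~Dodos and V.~Ferenczi \cite{dodosferenczi} proved that both classes are strongly bounded. O.~Kurka \cite[Theorem~1]{kurka2} obtained the following isometric version, which we will use.

\smallskip
(K) \emph{The members of an analytic set of spaces with a separable dual embed isometrically into one space with a shrinking monotone basis. This space can be taken reflexive if all the members are reflexive.}
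\smallskip

Kurka \cite{kurka3} also treated strictly convex spaces and spaces which are not isometrically universal. In the isomorphic setting, Dodos \cite{dodos} proved strong boundedness for the spaces not containing $C(2^{\N})$, and for the spaces not containing a given minimal space $H$, provided that $H$ does not contain $\ell_1$. Two questions about the excluded case remained (see the problems in \cite{dodostopics} and \cite[Section~5]{dodosquot}). Is the class of separable spaces not containing $\ell_1$ strongly bounded? Does every such space embed into a space with a basis not containing $\ell_1$? The second question is attributed to H.~P.~Rosenthal.

Our first result removes all assumptions on the analytic set in (K) and describes the subspaces of the universal space.

\begin{theorem} \label{thmmain}
Let $\mathcal{C}$ be an analytic set of separable Banach spaces and let $1<p<\infty$. Then there is a Banach space $E$ with a monotone basis into which all members of $\mathcal{C}$ embed isometrically and which has the following properties.

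{\rm (1)} Every infinite-dimensional subspace of $E$ contains $\ell_1$, or $\ell_p$, or an infinite-dimensional subspace of a member of $\mathcal{C}$.

{\rm (2)} If no member of $\mathcal{C}$ contains $C(2^{\N})$, then neither does $E$.

{\rm (3)} If all members of $\mathcal{C}$ have a separable dual, then the basis of $E$ is shrinking, and so $\ell_1$ does not occur in {\rm (1)}.

{\rm (4)} If all members of $\mathcal{C}$ are reflexive, then $E$ is reflexive.
\end{theorem}

Parts (3) and (4) alone are (K). For isomorphic embeddings, (1) and (2) can be obtained from \cite[Theorem~71]{argyrosdodos} and \cite{dodos}. That (1) can be achieved together with (3) and (4) appears to be new even for an isomorphic embedding of a single space. Unlike Th.~Schlumprecht's refinement of Zippin's theorem \cite{schlumprecht}, our result does not estimate the Szlenk index.

One would like to delete $\ell_1$ from (1). Our second result shows that this is impossible and answers both questions above in the negative.

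\begin{theorem} \label{thmcounter}
There are separable Banach spaces $X_\sigma$, $\sigma\in 2^{\N}$, none of which contains $\ell_1$, such that their isometric copies form an analytic set and the following statements hold.

{\rm (1)} Every separable Banach space which contains $X_\sigma$ for uncountably many $\sigma$ contains $\ell_1$.

{\rm (2)} Every Banach space with the bounded approximation property which contains some $X_\sigma$ contains $\ell_1$.
\end{theorem}

We record two consequences. The first settles the case of every minimal space. Recall that an infinite-dimensional space is \emph{minimal} if it embeds into each of its infinite-dimensional subspaces.

\begin{corollary} \label{corminimal}
Let $H$ be a minimal Banach space and let $\mathrm{NC}_H$ be the class of separable spaces not containing $H$. The following are equivalent:

{\rm (a)} $\mathrm{NC}_H$ is isometrically strongly bounded,

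{\rm (b)} $\mathrm{NC}_H$ is strongly bounded,

{\rm (c)} $H$ does not contain $\ell_1$.

\noindent Moreover, for every minimal $H$, the members of $\mathrm{NC}_H$ with a separable dual form an isometrically strongly bounded class, and so do the reflexive members.
\end{corollary}

The second shows that \cite[Corollary~2]{kurka2}, which concerns the Szlenk index, has no counterpart for the $\ell_1$-index of J.~Bourgain \cite{bourgain}.

\begin{corollary} \label{corindex}
There is $\xi<\omega_1$ such that every separable Banach space containing all separable spaces of $\ell_1$-index at most $\xi$ contains $\ell_1$.
\end{corollary}

We now fix the terminology. Banach spaces are real, subspaces are closed, and ``contains'' means ``contains an isomorphic copy of''. A basis is \emph{monotone} if its partial sum operators have norm at most $1$. For a separable space $Y$, the set $\mathcal{SE}(Y)$ of its subspaces carries the Effros-Borel structure, generated by the sets $\{X : X\cap O\neq\emptyset\}$ with $O\subset Y$ open. It is a standard Borel space. An \emph{analytic set of separable Banach spaces} is an analytic subset of $\mathcal{SE}(C(2^{\N}))$. We use freely that dense sequences in $X$ and in $B_X$ can be chosen as Borel functions of $X$, and that the isometry relation is therefore analytic (see \cite{bossard,kechris}).

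Let $W$ be a closed convex symmetric subset of the unit ball of a Banach space $A$, and let $\|\cdot\|_n$ be the norm with the unit ball $\overline{2^nW+2^{-n}B_A}$. The \emph{$p$-interpolation space} $E$ of $(A,W)$ consists of all $z\in A$ with
$$ \opnorm{z}=\Big(\sum_{n=1}^\infty \|z\|_n^p\Big)^{1/p}<\infty. $$
Let $\iota:E\to A$ be the inclusion. We need the following facts. The first three come from \cite[Lemma~1]{dfjp} and the fourth is \cite[Lemma~4]{kurka2}; the proofs given there for $p=2$ work for $1<p<\infty$. The last is a gliding hump argument in the $\ell_p$-sum of the spaces $(A,\|\cdot\|_n)$.

(I1) $\iota^*$ has dense range. If $W$ is weakly compact, then $E$ is reflexive.

(I2) For every $\eps>0$ there is $\lambda$ with $B_E\subset\lambda W+\eps B_A$.

(I3) If $A$ has a monotone basis whose partial sum operators map $W$ into $W$, then the basis vectors lying in $E$ form a monotone basis of $E$.

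(I4) If $X$ is a subspace of $A$ with $B_X\subset W$, then $\opnorm{\cdot}$ is a constant multiple of $\|\cdot\|$ on $X$.

(I5) An infinite-dimensional subspace of $E$ on which $\iota$ is strictly singular contains $\ell_p$.

We also use Rosenthal's theorem \cite{rosenthal1}: an operator on $C(2^{\N})$ whose adjoint has non-separable range is an isomorphism on some copy of $C(2^{\N})$.

We begin the proof of Theorem~\ref{thmmain} with a known perturbation lemma. Its second part goes back to \cite{lindpel} (see also \cite[Proposition~13]{dodos}).

\begin{lemma} \label{perturb}
Let $X$ and $V$ be subspaces of $Z$, with $V$ infinite-dimensional, and let $q:Z\to Z/X$ be the quotient map.

{\rm (a)} If $q$ is strictly singular on $V$, then an infinite-dimensional subspace of $V$ embeds into $X$.

{\rm (b)} If $V$ is isomorphic to $C(2^{\N})$ and $q$ is not an isomorphism on any copy of $c_0$ in $V$, then $X$ contains $C(2^{\N})$.
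\end{lemma}

\begin{proof}
For (a), choose a normalized basic sequence $(v_n)$ in $V$ with $\sum\|qv_n\|$ small and perturb it into $X$. For (b), identify $V$ with $C(2^{\N})$. If $O_1,O_2,\dots$ are disjoint clopen sets, then $\|q\one_{O_n}\|\to0$, for otherwise a subsequence of $(q\one_{O_n})$ would be equivalent to the basis of $c_0$. Hence there are non-empty clopen sets $O_s$, $s\in2^{<\N}$, such that $O_{s0},O_{s1}$ are disjoint subsets of $O_s$ which do not cover it and $\sum_s\|q\one_{O_s}\|$ is as small as we wish. Ordered by levels, the functions $\one_{O_s}$ form a monotone basic sequence. It spans a copy of $C(2^{<\N}\cup2^{\N})$, which contains $C(2^{\N})$, and it can be perturbed into $X$.
\end{proof}

Let $Y$ have a monotone basis $(e_i)$ with partial sum operators $P_0=0,P_1,P_2,\dots$. A \emph{multiplier} is a rational convex combination of these operators. Equivalently, it is a diagonal operator whose diagonal is a non-increasing, finitely supported sequence of rationals from $[0,1]$. For a subspace $X$ of $Y$, put
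$$ d(S,X)=\sup_{x\in B_X}\dist(Sx,X). $$
We call $X$ \emph{adapted} if, for all $n$ and $\eps>0$, there is a multiplier $S$ with $Se_n=e_n$ and $d(S,X)<\eps$. The next lemma uses N.~J.~Kalton's description of weak convergence of compact operators \cite{kalton}.

\begin{lemma} \label{shrinkadapted}
If the basis of $Y$ is shrinking, then every subspace $X$ of $Y$ is adapted.
\end{lemma}

\begin{proof}
The functions $f_k(x^{**},y^*)=x^{**}(P_k^*y^*|_X)$ are continuous and uniformly bounded on the weak$^*$ compact set $B_{X^{**}}\times B_{X^\perp}$. They tend to $0$ pointwise, because $P_k^*y^*\to y^*$ in norm. So they are weakly null, and some rational convex combination of $f_n,f_{n+1},\dots$ has supremum norm less than $\eps$. The same combination of $P_n,P_{n+1},\dots$ is the required multiplier.
\end{proof}

A general space has to be enlarged first. We use a pushout of the kind introduced in \cite{kisliakov}; it replaces the Bourgain-Pisier construction \cite{bourgainpisier} used in \cite{dodos}. We equip $C(2^{\N})$ with the Haar basis. This basis is monotone, and $P_{2^n}$ is the conditional expectation given the first $n$ coordinates.

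\begin{lemma} \label{pushout}
Every separable Banach space $X$ is isometric to a subspace $X'$ of an adapted subspace $Z$ of $C(2^{\N})$ such that $Z/X'$ is isometric to an $\ell_1$-sum of finite-dimensional spaces.
\end{lemma}

\begin{proof}
Put $\eps_m=2^{-m}$. Choose finite-dimensional subspaces $H_1\subset H_2\subset\dots$ of $X$ with dense union, and finite-codimensional subspaces $X_1\supset X_2\supset\dots$ with $\|a\|\le(1+\eps_n)\dist(a,X_n)$ for $a\in H_n$. Let $F_n$ be $X/X_n$ with its norm multiplied by $1+\eps_n$, and let $q_n:X\to F_n$ be the quotient map. Define
$$ Z=(X\oplus F_1\oplus F_2\oplus\cdots)_{\ell_1}\big/\,\overline{\mathrm{span}}\,\{a-q_na : n\in\N,\ a\in H_n\}. $$
Since $\|q_na\|\ge\|a\|$ on $H_n$, the space $X$ embeds isometrically into $Z$. The quotient $Z/X$ is the $\ell_1$-sum of the spaces $F_n/q_nH_n$.

Let $Q_m$ act as $q_m$ on $X$, as the identity on $F_n$ for $n<m$, and as the natural map $F_n\to F_m$ for $n\ge m$. It sends $a-q_na$, where $a\in H_n$, to $0$ if $n\ge m$ and to $(a-q_na)-(a-q_ma)$ if $n<m$. So it induces a finite rank operator on $Z$. We have $\|Q_m\|\le1+\eps_m$ and $Q_lQ_m=Q_{\min(l,m)}$. Also $Q_mz\to z$, since $Q_m$ eventually fixes each element of $H_n$ and of $F_n$. Put $Q_0=0$.

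It remains to embed $Z$ into $C(2^{\N})$ as an adapted subspace. Let $N_m$ be a finite $\eps_m$-net in $B_m=B_{Z^*}\cap Q_m^*Z^*$. Starting from $n_0=0$ and $\psi_0=0$, we choose $n_0<n_1<\dots$ and maps $\psi_m:2^{\N}\to B_m$ depending only on the first $n_m$ coordinates. Consider a cylinder of length $n_m$ on which $\psi_m=f$. We let $\psi_{m+1}$ equal $f$ on a part of relative measure at least $1-\eps_m$, and we let its other values on the cylinder be all $g\in N_{m+1}$ with $\|Q_m^*g-f\|\le4\eps_m$.

For $k\ge m$ we get $\|Q_m^*(\psi_{k+1}-\psi_k)\|\le8\eps_k$. Hence $\psi_k$ converges weak$^*$ to a weak$^*$ continuous map $\psi:2^{\N}\to B_{Z^*}$, and $\|Q_m^*\psi-\psi_m\|\le16\eps_m$ everywhere. The map $\psi$ is onto. Indeed, given $z^*\in B_{Z^*}$, choose $g_m\in N_m$ with $\|g_m-Q_m^*z^*\|\le2\eps_m$. Then $\|Q_m^*g_{m+1}-g_m\|\le4\eps_m$, so there is a point at which $\psi_m=g_m$ for all $m\ge1$, and there $\psi=z^*$.

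Thus $Jz=\psi(\cdot)(z)$ defines an isometry of $Z$ into $C(2^{\N})$. On each cylinder of length $n_m$, we have $\psi=\psi_m$ outside a set of relative measure at most $2\eps_m$. Therefore $\|P_{2^{n_m}}J-JQ_m\|\le20\eps_m$, and $JZ$ is adapted.
\end{proof}

The next lemma is the amalgamation itself. It combines the tree space of \cite[Section~3]{kurka1} with A.~Pe\l czy\'nski's device of splitting finite rank operators into small rank one steps \cite{pelczynski}. Step~4 is a variant of the thinness argument of \cite{argyrosdodos}.

\begin{lemma} \label{amalgam}
Let $Y$ have a monotone basis, let $1<p<\infty$, and let $\mathcal{D}\subset\mathcal{SE}(Y)$ be an analytic set of adapted subspaces, at least one of them infinite-dimensional. Then all members of $\mathcal{D}$ embed isometrically into a space $E$ with a monotone basis such that:

{\rm (a)} every infinite-dimensional subspace of $E$ contains $\ell_p$ or an infinite-dimensional subspace of a member of $\mathcal{D}$,

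{\rm (b)} if $E$ contains $C(2^{\N})$, then so does a member of $\mathcal{D}$,

{\rm (c)} if the basis of $Y$ is shrinking, then so is the basis of $E$, and if $Y$ is reflexive, then so is $E$.
\end{lemma}

\begin{proof}
\emph{Step 1: codes.} Fix a countable dense subset of $Y$. A \emph{code} of a subspace $X$ is a sequence $(S_k,N_k)_{k\ge1}$, where $S_k$ is a multiplier and $N_k$ is a finite subset of the dense set, such that, with $S_0=0$:

(C1) $S_k-S_{k-1}=\theta_k\,e^*_{i_k}\otimes e_{i_k}$ for some $\theta_k>0$ and some $i_k$, and for each $i$ we have $S_ke_i=e_i$ for all large $k$,

(C2) $d(S_k,X)\to0$,

(C3) the Hausdorff distance between $N_k$ and $S_kB_X$ is at most $1/k$.

Every adapted $X$ has a code. To see this, choose multipliers $T_0=0,T_1,T_2,\dots$ with $d(T_n,X)\to0$ such that $T_{n+1}e_i=e_i$ whenever $i\le n+1$ or $T_ne_i\ne0$. List the operators
$$ T_n+\frac1{n+1}(aI+P_i)(T_{n+1}-T_n),\qquad n\ge0,\quad 0\le a\le n,\quad i\ge0, $$
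in the lexicographic order of $(n,a,i)$, omitting repetitions. Each is a multiplier and lies within $2/(n+1)$ of a convex combination of $T_n$ and $T_{n+1}$. So (C1) and (C2) hold, and (C3) is arranged by compactness.

A code determines $X$, because $B_X=\{y:\dist(y,N_k)\to0\}$. The relation of being a code of $X$ is Borel. Hence the codes of members of $\mathcal{D}$ form an analytic subset of $\Lambda^{\N}$ for a countable set $\Lambda$. By \cite[(25.2)]{kechris}, this set is the projection of the set of branches of a pruned tree on $\Lambda\times\N$. Let $\T$ be this tree without its root; by a branch we mean an infinite branch. The last step of a node $t$ provides $S_t,\theta_t$ and $i_t$. A branch $\sigma$ provides a code of a space $X_\sigma\in\mathcal{D}$, and all members of $\mathcal{D}$ arise in this way.

\emph{Step 2: the space.} Let $A$ be the completion of $c_{00}(\T)$ under the norm
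$$ \|z\|=\sup_{t\in\T}\|U_tz\|_Y,\qquad\text{where}\quad U_tz=\sum_{s\subset t}z(s)e_{i_s}. $$
If $B\subset\T$ is closed under predecessors, then the restriction operator $\Pi_B$ has norm at most $1$. We enumerate $\T$ so that every node comes after its predecessors. The unit vectors $u_t$ then form a monotone basis of $A$. The restriction $Q_s$ to the set $\{t:s\subset t\}$ has norm at most $2$. For $y\in Y$, put
$$ J_ty=\sum_{s\subset t}\theta_se^*_{i_s}(y)\,u_s. $$
Then $U_sJ_ty=S_{s\wedge t}\,y$, where $s\wedge t$ is the longest common initial segment and $S_\emptyset=0$. For a branch $\sigma$, it follows that $J_\sigma y=\lim_kJ_{\sigma|k}y$ exists and that $J_\sigma:Y\to A$ is an isometry. Let
$$ G=\{J_tx : \sigma\text{ is a branch},\ t\subset\sigma,\ x\in B_{X_\sigma}\},\qquad W=\overline{\mathrm{co}}\,G, $$
and let $E$ be the $p$-interpolation space of $(A,W)$. The set $G$ is invariant under the operators $\Pi_B$, and $J_\sigma B_{X_\sigma}\subset W\subset B_A$. By (I3) and (I4), $E$ has a monotone basis and contains an isometric copy of every $X_\sigma$.

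For a branch $\sigma$, put $U_\sigma=\lim_kU_{\sigma|k}$ (pointwise) and
$$ D_l^\sigma=U_{\sigma|l}-S_{\sigma|l}U_\sigma,\qquad D^\sigma z=(D^\sigma_lz)_{l\ge1}. $$
Each $D_l^\sigma$ has finite rank and norm at most $2$, and $D_l^\sigma z\to0$. So $D^\sigma$ maps $A$ into a $c_0$-sum of finite-dimensional spaces. Clearly,
\begin{equation} \label{branch}
\|\Pi_\sigma z\|\le\|U_\sigma z\|+\|D^\sigma z\|,\qquad z\in A.
\end{equation}

\emph{Step 3: proof of {\rm (c)}.} Let the basis of $Y$ be shrinking and let $(z_n)$ be a bounded block sequence supported by a branch $\sigma$. Each index $i$ occurs only finitely often along $\sigma$. So $U_\sigma z_n$ and $D^\sigma z_n$ tend to $0$ coordinatewise, hence weakly. By \eqref{branch}, $(z_n)$ is weakly null. Thus the basis is shrinking on every branch. When the norm of a tree space is the supremum of monotone norms on the branches, this implies that the whole basis is shrinking \cite[Proposition~3.5]{kurka1}. By (I1), the basis of $E$ is shrinking as well.

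Let $Y$ be reflexive, so that its basis is shrinking, and let $J_{t_n}x_n\in G$. Passing to a subsequence, we may assume that $x_n\to y$ weakly and that the sets $\{s:s\subset t_n\}$ converge pointwise. Then $J_{t_n}x_n$ converges coordinatewise to $0$, to some $J_ty$ or to some $J_\sigma y$. The convergence is weak, since the basis of $A$ is shrinking. By Krein's theorem, $W$ is weakly compact, and $E$ is reflexive.

\emph{Step 4: subspaces on which $\iota$ is an isomorphism.} Let $V$ be such a subspace of infinite dimension, regarded as a subspace of $A$. There are numbers $\gamma_r\to0$ with the following property. If $L_1,\dots,L_r$ are operators on $A$ of norm at most $2$ and each element of $G$ is annihilated by all but at most one of them, then
\begin{equation} \label{thin}
\min_i\|L_iv\|\le\gamma_r\|v\|,\qquad v\in V.
\end{equation}
Indeed, $\sum_i\|L_iw\|\le2$ for $w\in W$. By (I2) we have $B_V\subset\lambda W+\eps B_A$ with $\eps$ arbitrarily small, and then the minimum is at most $2\lambda/r+2\eps$ on $B_V$. In particular, \eqref{thin} applies to $Q_{s_1},\dots,Q_{s_r}$ for pairwise incomparable nodes $s_i$.

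We claim first that \emph{each $D^\sigma$ is strictly singular on $V$.} Write $S_l=S_{\sigma|l}$, and let $I_l$ be the set of indices at which the diagonal of $S_l$ lies in $(0,1)$. These sets are finite, and each index belongs to finitely many of them. If $t\wedge\sigma=\sigma|k$, then
$$ D_l^\sigma J_tx=(S_{\min(k,l)}-S_lS_k)x, $$
which vanishes unless $I_k$ meets $I_l$. Suppose that $D^\sigma$ is an isomorphism on an infinite-dimensional $V_1\subset V$. For any $r$, a gliding hump argument in the $c_0$-sum gives $v\in V_1$ and indices $l_1<\dots<l_r$ with $\|D^\sigma v\|\le2$ and $\|D^\sigma_{l_i}v\|\ge1/2$. The indices can be taken so far apart that no $I_k$ meets two of the sets $I_{l_i}$. As $\|v\|$ is bounded independently of $r$, this contradicts \eqref{thin}.

We claim next that \emph{for some finite union $B$ of branches, $\Pi_B$ is an isomorphism on a finite-codimensional subspace of $V$.} Suppose not. Fix $r$ and put $\eta=1/(8r)$. For any finite union $B$ of branches, there are unit vectors $v_n\in V$ which tend to $0$ coordinatewise and satisfy $\Pi_Bv_n\to0$. We may assume that $\lim_n\|Q_sv_n\|$ exists for every $s$. By \eqref{thin}, the set of nodes where this limit exceeds $\eta$ has antichains of bounded size, so it is covered by finitely many branches. Repeating this, we obtain finite unions of branches $\emptyset=B_0\subset B_1\subset\dots\subset B_r$ and coordinatewise null sequences $(v_n^i)_n$ of unit vectors in $V$ with
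$$ \Pi_{B_{i-1}}v_n^i\to0,\qquad\lim_n\|Q_sv_n^i\|\le\eta\quad\text{for }s\notin B_i. $$
Now choose finitely supported vectors $z_r,z_{r-1},\dots,z_1$, in this order, so that:
\begin{itemize}
\item $\|z_i-v_i\|<\eta$ for some term $v_i$ of $(v_n^i)_n$,
\item $\supp z_i$ misses $B_{i-1}$ and comes after $\supp z_{i'}$ for all $i'>i$,
\item $\|Q_sz_i\|\le4\eta$ whenever $s\in\supp z_{i'}$ and $i'>i$.
\end{itemize}
The last condition can be met because these finitely many nodes $s$ lie outside $B_i$.

Put $z=\sum_iz_i$. If $i$ is the largest index such that a given branch $\sigma$ meets $\supp z_i$, then $\|\Pi_\sigma z_{i'}\|\le4\eta$ for $i'<i$. Hence $\|z\|\le1+\eta+4r\eta\le2$. Let $s_i$ be the first node of $\supp z_i$ on a branch where $z_i$ attains its norm. Then $\|Q_sz_i\|\ge1-\eta>4\eta$ for all $s\subset s_i$, so the nodes $s_i$ are pairwise incomparable. Moreover, $Q_{s_i}z_{i'}=0$ for $i'>i$, and so $\|Q_{s_i}z\|\ge1-4r\eta=1/2$. The vector $v=\sum_iv_i\in V$ thus satisfies $\|v\|\le3$ and $\|Q_{s_i}v\|\ge1/4$ for all $i$. For large $r$, this contradicts \eqref{thin}.

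\emph{Step 5: proof of {\rm (a)} and {\rm (b)}.} Let $V$ be as in Step~4 and let $B$ be the union of $\sigma_1,\dots,\sigma_r$. By \eqref{branch}, the two claims and the stability of upper semi-Fredholm operators under strictly singular perturbations, the operator
$$ U=(U_{\sigma_1},\dots,U_{\sigma_r}):V\to Y^r $$
is an isomorphism on a finite-codimensional subspace $V_0$ of $V$.

Let $\sigma$ be a branch and $w=J_tx\in G$, with $t\wedge\sigma=\sigma|k$. Then $U_\sigma w=S_{\sigma|k}x$. If $k\ge1$, then (C3), applied to $\sigma$ and to the branch from which $w$ comes, gives
$$ \dist(U_\sigma w,X_\sigma)\le2/k+d(S_{\sigma|k},X_\sigma). $$
The right-hand side tends to $0$, and each $S_{\sigma|k}$ has finite rank. So the image of $U_\sigma G$ in $Y/X_\sigma$ is relatively compact. By (I2), the quotient map $Y^r\to Y^r/X$, where $X=X_{\sigma_1}\oplus\dots\oplus X_{\sigma_r}$, is compact on $UV_0$. By Lemma~\ref{perturb}(a), an infinite-dimensional subspace of $V$ embeds into $X$, and a further one embeds into some $X_{\sigma_i}$. Together with (I5), this proves (a).

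Suppose that $E$ contains $C(2^{\N})$. By (I1) and Rosenthal's theorem, we may take $V$, and hence $V_0$, isomorphic to $C(2^{\N})$. By Lemma~\ref{perturb}(b), $X$ contains $C(2^{\N})$. Applying Rosenthal's theorem to the coordinate projections of $X$, we see that so does some $X_{\sigma_i}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
We may assume that $\mathcal{C}$ contains a copy of $\ell_p$. Suppose first that all members of $\mathcal{C}$ have a separable dual. Let $Y$ be the space given by (K), reflexive if all members are. Let $\mathcal{D}$ consist of the subspaces of $Y$ isometric to a member of $\mathcal{C}$. Lemmas~\ref{shrinkadapted} and~\ref{amalgam} give all assertions.

In the remaining case we need only (1) and (2). Let $Y=C(2^{\N})$. Let $\mathcal{D}$ consist of the adapted subspaces $Z$ that have a subspace $X$, isometric to a member of $\mathcal{C}$, for which $Z/X$ is isometric to an $\ell_1$-sum of finite-dimensional spaces. This set is analytic. Indeed, being adapted is a Borel condition. The condition on $Z/X$ says that there are $z_n\in Z$ and a partition of $\N$ into finite intervals $I_k$ such that $X$ and the $z_n$ span a dense subspace of $Z$ and
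$$ \dist\Big(\sum_na_nz_n,X\Big)=\sum_k\dist\Big(\sum_{n\in I_k}a_nz_n,X\Big) $$
for all finitely supported rational sequences $(a_n)$.

By Lemma~\ref{pushout}, every member of $\mathcal{C}$ embeds isometrically into the space $E$ given by Lemma~\ref{amalgam}. Every infinite-dimensional subspace of $Z/X$ contains $\ell_1$. So Lemma~\ref{perturb} turns (a) and (b) of Lemma~\ref{amalgam} into (1) and (2).
\end{proof}

We turn to Theorem~\ref{thmcounter}, whose proof does not depend on Theorem~\ref{thmmain}. The spaces will be spanned by functions concentrated near lines in a compact group. Averaging over the lines through a point gives a bump at half of the points and almost zero at the others. An operator which nearly fixes the bumps must then produce Rademacher-like oscillations along the lines, and these force a copy of $\ell_1$.

Testing operators by an averaged trace goes back to P.~Enflo \cite{enflo}. Our use of shears is modelled on the classical proof of relative property~(T) (see \cite{burger}). Other recent constructions of spaces without the bounded approximation property appear in \cite{ma,openai}; we do not use them.

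Fix a power $N\ge2$ of $2$, the field $\F$ with $N$ elements, and a function $\chi:\F\to\{0,1\}$ taking each value $N/2$ times. Let $R$ be the compact ring of power series $a=\sum_{n\ge0}a_n\varpi^n$ over $\F$. Put $\ord a=\min\{n:a_n\ne0\}$, with $\ord0=\infty$, and $a^\flat=\sum_{n\ge0}a_{n+1}\varpi^n$. Let
$$ M=R^2,\qquad\ord(a,b)=\min(\ord a,\ord b),\qquad K=R\times R\times M^{\N}. $$
Points of $K$ are written $\kappa=(x,y,t)$ with $t=(t_l)_{l\ge1}$. Compact groups carry their Haar probability measures. We regard $\sigma\in2^{\N}$ as an element of $R$ with coefficients $0$ and $1$.

For $c\in\F$, define maps of $M$ by
\begin{gather*}
g^\sigma_{0,c}(a,b)=(a+c\sigma,b),\\
g^\sigma_{1,c}(a,b)=(a+cb^\flat,b),\qquad g^\sigma_{2,c}(a,b)=(a,b+ca^\flat).
\end{gather*}
They are continuous measure preserving involutions, as the characteristic is $2$. The last two are additive, do not depend on $\sigma$, and change the order by at most $1$. For $n\ge1$, the set $\{d\in M:\ord d\ge1\}$ is partitioned into the clopen sets
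\begin{align*}
\Gamma_0^n&=\{d:\ord d\ge n\},\\
\Gamma_1^n&=\{d=(a,b):1\le\ord d<n,\ \ord b=\ord d\},\\
\Gamma_2^n&=\{d=(a,b):1\le\ord d<n,\ \ord b>\ord d\}.
\end{align*}
If $(a,b)\in\Gamma_1^n$ and $e=\ord b$, then the coefficient of $\varpi^{e-1}$ in $a+cb^\flat$ is $cb_e$, which determines $c$. So the sets $g^\sigma_{1,c}(\Gamma_1^n)$, $c\in\F$, are pairwise disjoint. The same argument applies to $\Gamma_2^n$. Therefore,
\begin{equation} \label{disjoint}
\sum_{c\in\F}\one_{\Gamma_k^n}\big(g^\sigma_{k,c}(d)\big)\le1,\qquad k=1,2,\quad d\in M.
\end{equation}

For $i=(k,c)\in\{0,1,2\}\times\F$, define a measure preserving homeomorphism of $K$ by
$$ \Phi_i^\sigma(x,y,t)=(x,y,\tilde t\,),\qquad\tilde t_l=\begin{cases}t_l&\text{if }\chi(x_l)=0,\\ g_i^\sigma(t_l)&\text{if }\chi(x_l)=1,\end{cases} $$
where $x_l$ is the $l$th coefficient of $x$. This map is also an involution. For $m\ge2$, let $\phi_m$ be $0$ on $[0,m]$, $1$ on $[m+N,\infty]$ and affine in between, and put
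$$ \varphi_m(t)=\phi_m\Big(\min_{l<m}\ord t_l\Big),\qquad t\in M^{\N}. $$
For $\omega=(\alpha,\beta,s)\in K$ and $\kappa=(x,y,t)\in K$, define functions of $\kappa'=(x',y',t')$ by
\begin{align*}
h_\omega^{m,n,k}(\kappa')&=\one[\ord(y'-\alpha x'-\beta)>m]\;\varphi_m(t'-s)\;\one_{\Gamma_k^n}(t'_m-s_m),\\
b_\kappa^m(\kappa')&=\one[\ord(x'-x,\,y'-y)>m]\;\varphi_m(t'-t)\;\one[\ord(t'_m-t_m)\ge1].
\end{align*}
They are continuous, with values in $[0,1]$, and $b^m_\kappa(\kappa)=1$. Once $m$ (and $n$) is fixed, they depend on finitely many coefficients of $\omega$ or $\kappa$. Let $W_\sigma$ be the countable set of all functions
$$ h_\omega^{m,n,k}\circ\Phi^\sigma_{k,c}\qquad\text{and}\qquad b_\kappa^m, $$
and let $\widehat W_\sigma$ be its closed convex symmetric hull in $C(K)$. We define $X_\sigma^N$ as the closed span of $W_\sigma$ in the $2$-interpolation space of $(C(K),\widehat W_\sigma)$.

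If $f\in\lambda\widehat W_\sigma$, then $\|f\|_n\le\min(2^{-n}\lambda,2^n\|f\|_\infty)$. Summing two geometric series, we get the second of the inequalities
\begin{equation} \label{interp}
\tfrac13\|f\|_\infty\le\opnorm{f}\le2\sqrt{\lambda\|f\|_\infty}.
\end{equation}
The first holds throughout $X^N_\sigma$, as $\|f\|_\infty\le\frac52\|f\|_1$. Also, $\opnorm{f}\le1$ on $W_\sigma$.

\begin{lemma} \label{noell1}
The space $X_\sigma^N$ does not contain $\ell_1$.
\end{lemma}

\begin{proof}
We show that every sequence in $W_\sigma$ has a pointwise convergent subsequence. We pass to subsequences freely, so the parameters $m$ and $n$ are constant or tend to infinity, $k$ and $c$ are constant, and $\omega$ and $\kappa$ converge. Convergence off one point is enough.

The functions $b_\kappa^m$ are finite in number for fixed $m$, and their supports shrink to a point if $m\to\infty$. For the other functions, we may drop the fixed map $\Phi^\sigma_{k,c}$. Consider the functions $h$ with parameters $m_j,n_j$ and $(\alpha_j,\beta_j,s^j)\to(\alpha,\beta,s)$. Each is the product of a function of $(x',y')$ and a function of $t'$.

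For constant $m_j$, the first factor ranges over a finite set. If $m_j\to\infty$, it tends to $0$ off the line $y'=\alpha x'+\beta$. On this line, it is the indicator of
$$ \{x':\ord((\alpha-\alpha_j)x'+\beta-\beta_j)>m_j\}, $$
which is empty or a coset of some $\varpi^{r_j}R$. Along a subsequence, these sets are constant or shrink to a point.

If $m_j\to\infty$, the supports of the second factors shrink to the point $s$. Let $m_j=m$ be constant. Then $\varphi_m(\cdot-s^j)$ is eventually constant. The membership of $d\ne0$ in $\Gamma_k^n$ does not change if we add to $d$ an element of larger order. So for $d\ne s_m$ we eventually have $\one_{\Gamma_k^{n_j}}(d-s^j_m)=\one_{\Gamma_k^{n_j}}(d-s_m)$, and this converges. A further subsequence converges at $d=s_m$ as well.

Thus $W_\sigma$ is weakly precompact, i.e., each of its sequences has a weakly Cauchy subsequence. This property passes to closed convex hulls \cite[Addendum]{rosenthal2}, hence to $\widehat W_\sigma$. By (I2) and a diagonal argument, the unit ball of $X_\sigma^N$ is weakly precompact in $C(K)$. By (I1), it is weakly precompact in $X^N_\sigma$.
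\end{proof}

Now fix $\sigma$. For $i=(k,c)$ and $\omega=(\alpha,\beta,s)$, consider the line
$$ \kappa_i(\omega,x)=\Phi_i^\sigma(x,\alpha x+\beta,s),\qquad x\in R. $$
Given $\alpha$ and $\kappa=(x,y,t)$, exactly one $\omega$ with first coordinate $\alpha$ satisfies $\kappa_i(\omega,x)=\kappa$. It is $\omega_i(\alpha,\kappa)=(\alpha,y-\alpha x,\tilde t\,)$, where $\Phi^\sigma_i\kappa=(x,y,\tilde t\,)$. The bijection $(\alpha,\kappa)\mapsto(\omega_i(\alpha,\kappa),x)$ preserves measure. For $m\ge2$, $n\ge1$ and $\tau\in2^{\N}$, put
$$ F_k(\kappa)=\frac1N\sum_{c\in\F}\int_R h^{m,n,k}_{\omega_{k,c}(\alpha,\kappa)}\circ\Phi^\tau_{k,c}\,d\alpha,\qquad k=0,1,2. $$
This is a finite convex combination of elements of $W_\tau$, and it is locally constant in $\kappa$. Note that the lines are taken from $\sigma$ and the functions from $\tau$.

\begin{lemma} \label{averages}
Assume that $\ord(\tau-\sigma)\ge m+N$, and let $\kappa=(x,y,t)$.

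{\rm (a)} If $\chi(x_m)=0$, then $\|F_0(\kappa)+F_1(\kappa)+F_2(\kappa)-b_\kappa^m\|_\infty\le3/N$.

{\rm (b)} If $\chi(x_m)=1$, then $\|F_k(\kappa)\|_\infty\le1/N$ for $k=1,2$. The same holds for $k=0$ if $\ord(\tau-\sigma)<n$.

{\rm (c)} $\int_KF_0(\kappa)(\kappa')\,d\kappa\le N^{-2n}$ for every $\kappa'\in K$.
\end{lemma}

\begin{proof}
Fix $\kappa'=(x',y',t')$. Write $\Phi^\sigma_{k,c}\kappa=(x,y,\tilde t\,)$ and $\Phi^\tau_{k,c}\kappa'=(x',y',\tilde t')$, and put $d^{k,c}=\tilde t'-\tilde t$. Then
$$ F_k(\kappa)(\kappa')=\frac\rho N\sum_{c\in\F}\varphi_m(d^{k,c})\,\one_{\Gamma_k^n}(d^{k,c}_m), $$
where $\rho$ is the measure of $\{\alpha:\ord(y'-y-\alpha(x'-x))>m\}$. As $\kappa$ varies, $\tilde t_m$ is uniformly distributed, and $\Gamma_0^n$ has measure $N^{-2n}$. This gives (c).

If $\ord(x'-x)\le m$, the set defining $\rho$ is empty or a coset of a subgroup of $\varpi R$. Then $\rho\le1/N$ and $b_\kappa^m(\kappa')=0$, so the estimates (a) and (b) hold at $\kappa'$.

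Let $\ord(x'-x)>m$. Then $\rho=\one[\ord(y'-y)>m]$, and $x'_l=x_l$ for $l\le m$. With $d=t'-t$, we have for $l\le m$
$$ d_l^{k,c}=\begin{cases}d_l&\text{if }\chi(x_l)=0,\\ g^\sigma_{k,c}(d_l)&\text{if }\chi(x_l)=1\text{ and }k=1,2,\\ d_l+(c(\tau-\sigma),0)&\text{if }\chi(x_l)=1\text{ and }k=0.\end{cases} $$
The shears change orders by at most $1$, and $\varphi_m$ ignores coefficients of index at least $m+N$. Hence $|\varphi_m(d^{k,c})-\varphi_m(d)|\le1/N$. Now (a) follows because the sets $\Gamma_k^n$ partition $\{\ord\ge1\}$. Part (b) for $k=1,2$ follows from \eqref{disjoint}. Finally, if $\ord(\tau-\sigma)<n$, then at most one of the points $d_m+(c(\tau-\sigma),0)$ lies in $\Gamma_0^n$.
\end{proof}

The absence of $\ell_1$ in the target space is used only in the next lemma. We put $r_m(x)=(-1)^{\chi(x_m)}$.

\begin{lemma} \label{oscillation}
Let $Z$ be a separable Banach space not containing $\ell_1$, and let $\kappa\mapsto\psi_\kappa$ be a bounded weak$^*$ Borel map from $K$ to $Z^*$. Then there are numbers $\eta_m\to0$, depending only on $\psi$ and $\sigma$, such that
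$$ \Big|\int_Kr_m(x)\,\psi_\kappa\big(TF_k(\kappa)\big)\,d\kappa\Big|\le\eta_m\|T\| $$
for all $m,n,k,\tau$ and all operators $T:X_\tau^N\to Z$.
\end{lemma}

\begin{proof}
Fix $i$ and $\omega$, and send $z\in Z$ to the function $x\mapsto\psi_{\kappa_i(\omega,x)}(z)$. This operator from $Z$ to $L_2(R)$ is compact, by Rosenthal's $\ell_1$-theorem and dominated convergence. Its adjoint maps the orthonormal sequence $(r_m)$ to a norm null sequence. That is, the weak$^*$ integrals
$$ \Lambda_{m,i,\omega}=\int_Rr_m(x)\,\psi_{\kappa_i(\omega,x)}\,dx $$
tend to $0$ in norm as $m\to\infty$. Their norms are bounded, and they are Borel in $\omega$ since $Z$ is separable. So $\eta_m=\max_i\int_K\|\Lambda_{m,i,\omega}\|\,d\omega\to0$. After the change of variables $(\alpha,\kappa)\mapsto(\omega,x)$, the integral in the statement becomes
$$ \frac1N\sum_{c\in\F}\int_K\Lambda_{m,(k,c),\omega}\big(T(h_\omega^{m,n,k}\circ\Phi^\tau_{k,c})\big)\,d\omega. $$
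It remains to recall that the elements of $W_\tau$ have norm at most $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcounter}]
Let $X_\sigma$ be the $\ell_2$-sum of the spaces $X_\sigma^N$, $N=2,4,8,\dots$. It is separable and, by Lemma~\ref{noell1}, it does not contain $\ell_1$.

For fixed $N$, we can list $W_\sigma$ as $f_1^\sigma,f_2^\sigma,\dots$ so that each $f_j^\sigma$ is locally constant in $\sigma$. We have
$$ \|f\|_n=\inf_a\max\Big(2^{-n}\sum_j|a_j|,\ 2^n\Big\|f-\sum_ja_jf_j^\sigma\Big\|_\infty\Big), $$
where $a$ ranges over finitely supported rational sequences. Hence $X_\sigma$ is densely spanned by a sequence whose rational combinations have norms that are Borel functions of $\sigma$. A subspace of $C(2^{\N})$ is isometric to some $X_\sigma$ exactly when there are $\sigma$ and a sequence with these norms that densely spans it. This is an analytic condition.

The proofs of (1) and (2) share the following estimate. Let $C\ge1$ and $N\ge(168C)^2$. Let $Z$ be a separable space not containing $\ell_1$, and let $J:X_\sigma^N\to Z$ be an operator with $\|Jf\|\ge\opnorm{f}$. By \eqref{interp} and the Hahn-Banach theorem, there are $\psi_\kappa\in3B_{Z^*}$ with $\psi_\kappa(Jf)=f(\kappa)$ for all $f$. We can make $\kappa\mapsto\psi_\kappa$ weak$^*$ Borel, since a continuous surjection between compact metrizable spaces has a Borel right inverse. Take $\eta_m$ from Lemma~\ref{oscillation} and fix $m$ with $3C\eta_m<1/8$.

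Suppose that $\tau$ and an operator $T:X_\tau^N\to Z$ satisfy
\begin{equation} \label{close}
\ord(\tau-\sigma)\ge m+N,\qquad\|T\|\le C,\qquad\max_\kappa\|Tb_\kappa^m-Jb_\kappa^m\|\le1/6.
\end{equation}
Let $K_e=\{\kappa:\chi(x_m)=e\}$ for $e=0,1$; both sets have measure $1/2$. Put $F=F_0+F_1+F_2$. For every $n$, Lemma~\ref{oscillation} gives
\begin{equation} \label{upper}
\int_{K_0}\psi_\kappa(TF(\kappa))\,d\kappa-\int_{K_1}\psi_\kappa(TF(\kappa))\,d\kappa\le3C\eta_m<\frac18.
\end{equation}
On the other hand, $\psi_\kappa(Tb_\kappa^m)\ge b_\kappa^m(\kappa)-3/6=1/2$. If $f\in X^N_\tau\cap4\widehat W_\tau$ and $\|f\|_\infty\le3/N$, then \eqref{interp} yields
\begin{equation} \label{small}
|\psi_\kappa(Tf)|\le3C\cdot2\sqrt{12/N}\le21C/\sqrt N\le1/8.
\end{equation}
By Lemma~\ref{averages}(a), the first integral in \eqref{upper} is therefore at least $3/16$. To reach a contradiction, it suffices to choose $n$ so that the second integral is at most $1/16+\eps$, where $\eps=1/8-3C\eta_m$ is positive, with a strict inequality.

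(1) Suppose that a separable space $Z$ without $\ell_1$ contains $X_\sigma$ for uncountably many $\sigma$. Then there are $C$, an uncountable set $\Sigma\subset2^{\N}$ and operators $J_\sigma:X_\sigma\to Z$, $\sigma\in\Sigma$, with $\|f\|\le\|J_\sigma f\|\le C\|f\|$. Choose $N\ge(168C)^2$ and restrict these operators to the summands $X^N_\sigma$. The bumps $b_\kappa^m$ form a countable set $\mathcal{B}$ common to all $X_\sigma^N$. The uncountable set
$$ \big\{\big(\sigma,(J_\sigma b)_{b\in\mathcal{B}}\big):\sigma\in\Sigma\big\}\subset2^{\N}\times Z^{\mathcal{B}} $$
lies in a separable metrizable space, so it has a non-isolated point. Let $\sigma$ correspond to this point, put $J=J_\sigma$, and choose $m$ as above. There are only finitely many bumps $b^m_\kappa$, so some $\tau\in\Sigma\setminus\{\sigma\}$ satisfies \eqref{close} with $T=J_\tau$. Take $n>\ord(\tau-\sigma)$. By Lemma~\ref{averages}(b) and \eqref{small}, the second integral in \eqref{upper} is at most $1/16$. This is a contradiction.

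(2) Suppose that $Z$ has the bounded approximation property and does not contain $\ell_1$, and that $J:X_\sigma\to Z$ satisfies $\|Jf\|\ge\|f\|$. There are $C\ge1$ and finite rank operators $T_j:X_\sigma\to Z$ of norm at most $C$ which converge to $J$ pointwise. Replace $Z$ by the separable subspace spanned by their ranges. Choose $N\ge(168C)^2$, restrict to $X_\sigma^N$, and choose $m$ as above. Then \eqref{close} holds with $\tau=\sigma$ and $T=T_j$ for some $j$.

Let $f^*\in(X_\sigma^N)^*$ and put $f=\int_K\operatorname{sgn}f^*(F_0(\kappa))\,F_0(\kappa)\,d\kappa$. Then $f\in\widehat W_\sigma$, and $\|f\|_\infty\le N^{-2n}$ by Lemma~\ref{averages}(c). By \eqref{interp},
$$ \int_K|f^*(F_0(\kappa))|\,d\kappa=f^*(f)\le2N^{-n}\|f^*\|. $$
Since $T$ has finite rank, $\int_K\|TF_0(\kappa)\|\,d\kappa\to0$ as $n\to\infty$. By Lemma~\ref{averages}(b) and \eqref{small}, the contribution of $F_1+F_2$ to the second integral in \eqref{upper} is at most $1/16$. So this integral is less than $1/16+\eps$ for large $n$, again a contradiction.
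\end{proof}

\begin{proof}[Proof of Corollary \ref{corminimal}]
Clearly (a) implies (b). If $H$ contains $\ell_1$, then $H$ also embeds into $\ell_1$. So $\mathrm{NC}_H=\mathrm{NC}_{\ell_1}$, and (b) fails by Theorem~\ref{thmcounter}(1).

Assume (c) and let $\mathcal{C}\subset\mathrm{NC}_H$ be analytic. A minimal space contains at most one of the spaces $\ell_p$, so we can choose $1<p<\infty$ such that $H$ does not contain $\ell_p$. Let $E$ be given by Theorem~\ref{thmmain}. If $E$ contained $H$, then by (1) an infinite-dimensional subspace of $H$, and hence $H$ itself, would embed into a member of $\mathcal{C}$. This proves (a).

The last assertion follows in the same way from (3) and (4). If $H$ contains $\ell_1$, it is just (K).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corindex}]
The $\ell_1$-index is a coanalytic rank on $\mathrm{NC}_{\ell_1}$ \cite[Theorem~4.4]{bossard}. It is therefore bounded by some $\xi<\omega_1$ on the analytic set from Theorem~\ref{thmcounter}. Part (1) of that theorem completes the proof.
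\end{proof}

\end{document}
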